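\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Variational lower bound for the speed of reaction diffusion fronts in arbitrary incompressible flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider reaction diffusion fronts carried by a bounded incompressible flow, in any dimension, for monostable and ignition reaction terms and for linear or doubly nonlinear diffusion. The Benguria--Depassier principle for the laminar speed $c_*$ is turned into an inequality satisfied by every solution in every such flow. We deduce that on large scales the burnt region contains the set given by Huygens' construction with speed $c_*$. In particular no flow of mean zero, however strong, rough or unsteady, brings the speed below $c_*$. For linear diffusion two further results follow. In a steady periodic flow the speed is strictly larger than $c_*$, unless the flow is orthogonal to the direction of propagation. In a steady ergodic random flow of any amplitude the burnt region has a deterministic convex asymptotic shape, which contains the ball of radius $c_*$. None of the results requires the KPP condition.

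\medskip\noindent
{\bf Mathematics Subject Classification} 35K57, 35K65, 35B27, 35C07, 80A25
\end{abstract}

\section{Introduction}

This paper deals with the speed of fronts of the equation
\begin{equation}\label{pde}
\partial_t u+V(x,t)\cdot\nabla u=\nabla\cdot\big(|\nabla u^m|^{p-2}\nabla u^m\big)+f(u),\qquad x\in\R^N,\quad 0\le u\le1,
\end{equation}
where $N\ge1$, $m>0$ and $p>1$. The flow is measurable and satisfies
\begin{equation}\label{flow}
\nabla\cdot V=0,\qquad |V|\le M,
\end{equation}
with no restriction on the size of $M$. The reaction term is continuous and, for some $\theta\in[0,1)$,
\begin{equation}\label{reaction}
f=0\ \text{ in }[0,\theta]\cup\{1\},\qquad f>0\ \text{ in }(\theta,1).
\end{equation}
It is called monostable if $\theta=0$ and of ignition type if $\theta>0$. For $m=1$, $p=2$, equation (\ref{pde}) is the standard model for the temperature of a premixed flame in a moving gas.

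When $V=0$, fronts advance at the laminar speed $c_*$, the least speed of a planar travelling wave. See \cite{KPP,AW} for linear diffusion and \cite{AV,DGQ} for doubly nonlinear diffusion. If the diffusion is linear and the KPP condition $f(u)\le f'(0)u$ holds, then $c_*=2\sqrt{f'(0)}$. In general there is no closed formula, but Benguria and Depassier found the characterization
\begin{equation}\label{vpIntro}
c_*=\sup_g\ p\Big(\frac m{p-1}\Big)^{(p-1)/p}\,
\frac{\int_0^1(-g')^{1/p}\,(u^{m-1}fg)^{(p-1)/p}\,du}{\int_0^1g\,du},
\end{equation}
where $g$ is positive and decreasing. They proved it in \cite{BD1,BD2} for linear diffusion, and in \cite{BD3} for concave $f$ and $m(p-1)\ge1$. Their derivation starts from the ordinary differential equation of the wave.

A flow wrinkles the front, and since Damk\"ohler \cite{Da} it has been expected to accelerate it. Under the KPP condition the speed is determined by the linearized equation and the effect of the flow is well understood. A periodic flow of mean zero never lowers the speed \cite{Be,BHN}, the large scale motion obeys a Hamilton--Jacobi equation \cite{MS}, and an asymptotic speed exists in random flows \cite{LS,NX}.

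The reaction terms of combustion do not satisfy this condition, and for them stirring has an adverse effect too: it dilutes the hot gas and may put the flame out \cite{CKR}. Pulsating fronts exist in periodic flows \cite{Xin,BH}. Their speed is known to increase in weak shear flows \cite{HPS}, and in two dimensions it is comparable to the square root of the effective diffusivity \cite{Zl}. For general flows the closest result is due to Kiselev and Ryzhik \cite{KR}, following \cite{CKOR}. They treat steady flows in a strip and solutions which increase in time, and bound the burning rate from below by a positive constant that is independent of the flow but is not sharp. We know of no earlier proof, even for steady periodic flows, that the speed is at least $c_*$.

Here we prove the sharp bound for arbitrary flows, by applying the trial functions of (\ref{vpIntro}) directly to the partial differential equation. Our main result (Theorem \ref{huygens} below) says that, on large scales, the burnt region contains every path $\xi(t)$ which starts inside it and satisfies
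\begin{equation}\label{pathIntro}
|\dot\xi-\bar V(\xi,t)|<c_*,
\end{equation}
where $\bar V$ is the locally averaged flow. In particular, if the flow has mean zero and the initial burnt region is large enough, then (Theorem \ref{spread})
\begin{equation}\label{spreadIntro}
\lim_{t\to\infty}\ \inf_{|x|\le ct}u(x,t)=1\qquad\text{for every }0<c<c_*.
\end{equation}
The case $V=0$ shows that $c_*$ cannot be replaced by a larger number. The flow need not be periodic, steady or smooth, and it may depend on $u$.

For linear diffusion we obtain two more results. In a periodic flow the ratio of the speed to $c_*$ is bounded below in terms of the area of the isotherms, and we determine when it equals one (Theorem \ref{periodic}). In a steady ergodic random flow the burnt region has a deterministic asymptotic shape, for every amplitude and in every dimension (Theorem \ref{shape}). Outside the KPP class such a shape was obtained by Lin and Zlato\v s \cite{LZ} for random ignition reactions without flow and $N\le3$. Their proof needs a bound on the width of the front. Ours does not, but the conclusion outside the shape is weaker: in general it holds in the mean, and for $\theta>0$ it does not exclude residual heat below the ignition temperature.

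Besides (\ref{vpIntro}), we borrow several ideas. Incompressibility and isoperimetry were used to prove enhancement and homogenization for the G-equation in \cite{CNS,CS,BIN}. In that model the normal speed of the front is postulated, whereas here it must be extracted from a diffuse reaction zone. We also use the Modica--Mortola bound of a perimeter by an energy, De Giorgi's iteration, and the subadditive method of first passage percolation.

The plan is the following. Section 2 gives the variational principle and its form for the partial differential equation. Section 3 proves the lower bound for arbitrary flows. Periodic flows are treated in Section 4 and random flows in Section 5. Two technical lemmas are proved in the Appendix.

\section{Variational Principle}

Let $V=0$ and let $u=U(x\cdot e-ct)$ be a decreasing planar wave. Its flux $y=|(U^m)'|^{p-1}$, regarded as a function of $u$, solves
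\begin{equation}\label{phase}
y'=c-F(u)\,y^{-1/(p-1)},\quad y>0\ \text{ in }(0,1),\qquad y(0)=y(1)=0,
\end{equation}
where $F(u)=mu^{m-1}f(u)$. The laminar speed $c_*$ is the infimum of the values of $c$ for which (\ref{phase}) has a solution. We set $c_*=\infty$ if there are none, as may happen for fast diffusion.

Let $\mathcal D$ be the set of functions $g(u)=\Gamma(u^m)$ with $\Gamma$ positive, nonincreasing and Lipschitz in $[0,1]$. For $g\in\mathcal D$ put
\begin{equation}\label{functional}
h=-g',\qquad k=p\,h^{1/p}\Big(\frac{Fg}{p-1}\Big)^{(p-1)/p},\qquad
\mathcal J[g]=\frac{\int_0^1k\,du}{\int_0^1g\,du}.
\end{equation}
This is the functional in (\ref{vpIntro}). Since we need the principle of \cite{BD1,BD2,BD3} under weaker hypotheses, we include a proof.

\begin{proposition}\label{laminar}
For all $m>0$, $p>1$ and $f$ as in (\ref{reaction}), $c_*=\sup_{\mathcal D}\mathcal J>0$. If $c_*$ is finite, then (\ref{phase}) has a solution with $c=c_*$.
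\end{proposition}

\begin{proof}
The supremum is clearly positive. By Young's inequality, for every $y>0$,
\begin{equation}\label{young}
hy+Fg\,y^{-1/(p-1)}\ge k,\qquad\text{with equality if }\ (p-1)h=Fg\,y^{-p/(p-1)}.
\end{equation}
If $y$ solves (\ref{phase}), multiplication by $g$ and integration by parts give
$c\int_0^1g=\int_0^1(hy+Fgy^{-1/(p-1)})\ge\int_0^1k$. Hence $c_*\ge\sup\mathcal J$.

Suppose now that $c=\sup\mathcal J$ is finite. Solve the differential equation in (\ref{phase}) backwards from $y_\delta(1)=\delta>0$. We have
\[
y_\delta(u)^{p/(p-1)}\le\delta^{p/(p-1)}+\frac p{p-1}\int_u^1F .
\]
On each compact subinterval of $(\theta,1)$ we have $y_\delta'\le-c$ whenever $y_\delta$ lies below a threshold independent of $\delta$. Thus $y_\delta$ exists in $(\theta,1]$ and has a positive lower bound, independent of $\delta$, on compact subsets of $(\theta,1)$. It extends continuously to $\theta$, since $y_\delta-cu$ is monotone.

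We claim that $y_\delta(\theta)\le c\theta+\delta$. Otherwise $y_\delta$, continued with slope $c$ in $[0,\theta]$, is positive in $[0,1]$ and $y_\delta(0)>\delta$. The function
\[
g=\exp\Big(-\frac1{p-1}\int_0^uF\,y_\delta^{-p/(p-1)}\Big)
\]
then belongs to $\mathcal D$ and gives equality in (\ref{young}), so that $k=cg-(gy_\delta)'$. Therefore
$\int_0^1k=c\int_0^1g+g(0)y_\delta(0)-g(1)\delta>c\int_0^1g$, contrary to the choice of $c$.

As $\delta\downarrow0$, $y_\delta$ decreases to a positive solution $y$ in $(\theta,1)$ with $y(1)=0$ and $y(\theta)\le c\theta$. For $\theta=0$ this solves (\ref{phase}). For $\theta>0$ write $y(\theta)=(c-\beta)\theta$ with $0\le\beta\le c$. Integrating over $(\theta,1)$ as above, we get for every $g\in\mathcal D$
\[
\int_0^1k\le c\int_\theta^1g+g(\theta)y(\theta)\le c\int_0^1g-\beta\int_0^\theta g\le(c-\beta\theta)\int_0^1g .
\]
Hence $\beta=0$, and setting $y=cu$ in $[0,\theta]$ completes the solution.
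\end{proof}

We pass to the partial differential equation, and allow a source larger than $f(u)$. Write $z=u^m$ and $A=|\nabla z|^{p-2}\nabla z$. By a \emph{solution} we mean a function $u\in C([0,\infty);L^1_{\rm loc}(\R^N))$ with $0\le u\le1$ and $z\in L^p_{\rm loc}([0,\infty);W^{1,p}_{\rm loc}(\R^N))$ such that
\begin{equation}\label{weak}
\partial_tu+\nabla\cdot(uV)=\nabla\cdot A+r,\qquad r\in L^\infty,\quad r\ge f(u),
\end{equation}
in the sense of distributions. Pointwise bounds on $u$ are understood for every $t$ and almost every $x$. Sections 2 and 3 apply to every such solution, and use neither uniqueness nor comparison.

To a trial function we associate the two primitives
\[
W(u)=\int_u^1g,\qquad \Lambda(u)=\int_u^1k,\qquad\text{so that}\quad \mathcal J[g]=\frac{\Lambda(0)}{W(0)}.
\]

\begin{lemma}\label{local}
Let $g(u)=\Gamma(u^m)$, with $\Gamma\ge0$ nonincreasing and Lipschitz. Let $u$ be a solution and set $\Phi=|\Gamma'(z)|\,|\nabla z|^p+r\,g(u)$. For $0\le t_1<t_2$ and every Lipschitz $\phi(x,t)\ge0$ with bounded support in $x$,
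\begin{equation}\label{main}
\Big[\int\phi\,W(u)\,dx\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\phi\,\Phi
\le\int_{t_1}^{t_2}\!\!\int\Big(W(u)(\partial_t\phi+V\cdot\nabla\phi)+g(u)\,A\cdot\nabla\phi\Big).
\end{equation}
Moreover,
\begin{equation}\label{perimeter}
\Phi\ge|\nabla\Lambda(u)| .
\end{equation}
\end{lemma}

\begin{proof}
We multiply (\ref{weak}) by $\phi\,g(u)$ and justify this as in \cite{AL}. Since $W$ is convex,
\[
W(u(t))-W(u(t-\tau))\le-g(u(t))\,\big(u(t)-u(t-\tau)\big).
\]
Multiply by $\phi(t)/\tau$ and integrate over $\R^N\times(t_1+\tau,t_2)$. On the right use (\ref{weak}), integrated over $(t-\tau,t)$, with the test function $\phi(t)g(u(t))\in W^{1,p}$. The time averages of $uV-A$ and of $r$ converge in $L^{p/(p-1)}_{\rm loc}$ as $\tau\to0$. Hence
\[
\Big[\int\phi W\Big]_{t_1}^{t_2}-\iint W\partial_t\phi\le\iint\big((A-uV)\cdot\nabla(\phi g)-r\phi g\big).
\]
Here $A\cdot\nabla g=-|\Gamma'|\,|\nabla z|^p$. Also $u\nabla g=\nabla(ug+W)$, so incompressibility gives
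\[
-\int uV\cdot\nabla(\phi g)=-\int ug\,V\cdot\nabla\phi+\int(ug+W)\,V\cdot\nabla\phi=\int W\,V\cdot\nabla\phi .
\]
This proves (\ref{main}). As a function of $z$, $\Lambda$ has derivative $-p|\Gamma'|^{1/p}(fg/(p-1))^{(p-1)/p}$. Since $r\ge f(u)$, (\ref{perimeter}) is again Young's inequality.
\end{proof}

One special case will be used repeatedly. Take $\Gamma=(\ell-z)_+$ with $0<\ell\le2$, and denote its primitive by $W_\ell$. Take $\phi=\zeta^p$ with $0\le\zeta\le1$. Absorbing the last term of (\ref{main}), we obtain
\begin{multline}\label{cacc}
\Big[\int\zeta^pW_\ell(u)\Big]_{t_1}^{t_2}+\iint_{\{z<\ell\}}\zeta^p\Big(\frac12|\nabla z|^p+r(\ell-z)\Big)\\
\le\iint_{\{z<\ell\}}\Big(W_\ell(u)\,(\partial_t+V\cdot\nabla)\zeta^p+C_p|\nabla\zeta|^p\Big).
\end{multline}
Choose $\ell=2$ and a cutoff $\zeta(x)$ between the balls $B_R(x_0)$ and $B_{2R}(x_0)$. For all $R\ge1$, $x_0\in\R^N$ and $t_0\ge0$ this gives
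\begin{equation}\label{energy}
\int_{t_0}^{t_0+R}\!\!\int_{B_R(x_0)}\big(|\nabla z|^p+r\big)\le C(N,p,M)\,R^N .
\end{equation}
The cylinder has volume of order $R^{N+1}$, so the reaction zone fills only a small fraction of it.

The next lemma shows that a ball which is mostly burnt is soon completely burnt near its center. It is proved in the Appendix.

\begin{lemma}\label{clear}
Let $a,b\in(\theta,1)$ and $\sigma=1/(8M+8)$. There are $\eta>0$ and $R_*>0$, depending only on $a,b,N,m,p,M,f$, with the following property. If $u$ is a solution, $R\ge R_*$ and
\[
\big|\{x\in B_R(x_0):u(x,t_0)<a\}\big|\le\eta R^N,
\]
then $u\ge b$ in $B_{\sigma R}(x_0)\times[t_0+\sigma R,\,t_0+2\sigma R]$.
\end{lemma}

\section{A lower bound on the speed for arbitrary flows}

To look at distances and times of order $1/\eps$, we rescale (\ref{weak}) to
\begin{equation}\label{scaled}
\partial_tu_\eps+V_\eps\cdot\nabla u_\eps=\eps^{p-1}\nabla\cdot\big(|\nabla u_\eps^m|^{p-2}\nabla u_\eps^m\big)+\eps^{-1}r_\eps,\qquad r_\eps\ge f(u_\eps).
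\end{equation}
Here $\eps$ runs through a sequence tending to zero. We write $\langle V\rangle_l(x,t)$ for the average of $V$ over the cube $(x,t)+[0,l]^{N+1}$.

Let $\bar V$ be a bounded continuous vector field in $\R^N\times[0,\infty)$, and let $\mathcal O\subset\R^N$ be open. Huygens' construction produces the set
\[
\mathcal R=\big\{(\xi(T),T):\ T>0,\ \xi\in C^1([0,T];\R^N),\ \xi(0)\in\mathcal O,\ |\dot\xi-\bar V(\xi,t)|<c_*\text{ in }[0,T]\big\}.
\]

\begin{theorem}[Huygens' construction is a lower bound]\label{huygens}
Let $m>0$, $p>1$, and let $f$ satisfy (\ref{reaction}). Let the flows $V_\eps$ satisfy (\ref{flow}) with the same $M$. Let $u_\eps$ solve (\ref{scaled}) with $u_\eps(\cdot,0)\ge a$ in $\mathcal O$, where $a\in(\theta,1)$. Assume that either

\medskip\noindent
{\rm i)} $\theta=0$ and $V_\eps\to\bar V$ in the sense of distributions, or

\medskip\noindent
{\rm ii)} for every compact $K\subset\R^N\times(0,\infty)$,
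\[
\inf_{L>0}\ \limsup_{\eps\to0}\ \big\|\langle V_\eps-\bar V\rangle_{\eps L}\big\|_{L^1(K)}=0 .
\]
Then $u_\eps\to1$ uniformly on compact subsets of $\mathcal R$.
\end{theorem}

Condition ii) says that the fluctuations of the flow average out, at most points, over a large number of front widths. The hypotheses i) and ii) enter only through the following lemma, which is also proved in the Appendix.

\begin{lemma}\label{flux}
Under {\rm i)} or {\rm ii)}, $W(u_\eps)(V_\eps-\bar V)\to0$ in the sense of distributions in $\R^N\times(0,\infty)$, for every $W\in C[0,1]$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{huygens}]
Take a path $\xi$ as in the definition of $\mathcal R$. Extend it to an interval $[0,T']$, $T'>T$, keeping the strict inequality. By Proposition \ref{laminar} there is $g\in\mathcal D$ with $J=\mathcal J[g]>\max|\dot\xi-\bar V(\xi,t)|$. Choose $\rho>0$ so small that $B_{4\rho}(\xi(0))\subset\mathcal O$ and
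\begin{equation}\label{tube}
|\dot\xi(t)-\bar V(x,t)|\le J\qquad\text{for }|x-\xi(t)|\le2\rho,\quad 0\le t\le T'.
\end{equation}

\medskip\noindent
{\bf Step 1. The limiting inequality.} In the present variables (\ref{energy}) reads
\begin{equation}\label{scaledenergy}
\iint_K\big(|\eps\nabla u_\eps^m|^p+r_\eps\big)\le C_K\,\eps\qquad\text{for every compact }K.
\end{equation}
In particular $f(u_\eps)\to0$ in $L^1_{\rm loc}$. Along a subsequence, $W(u_\eps)\rightharpoonup w$ and $\Lambda(u_\eps)\rightharpoonup\lambda$ weakly-$*$ in $L^\infty$.

Put $C_0=\Lambda(0)/W(\theta)$. In $[0,\theta]$ we have $\Lambda=\Lambda(0)=JW(0)$, and both $W$ and $\Lambda$ vanish at $u=1$. So the continuous functions $(JW-\Lambda)_+$ and $(\Lambda-C_0W)_+$ vanish wherever $f$ does. Evaluated at $u_\eps$ they tend to zero in $L^1_{\rm loc}$, and therefore
\begin{equation}\label{order}
0\le Jw\le\lambda\le C_0\,w .
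\end{equation}

Let $\phi\ge0$ belong to $C^1_c(\R^N\times(0,\infty))$, and let $X$ be a Lipschitz vector field with $|X|\le1$. By Lemma \ref{local},
\begin{align*}
\iint\Lambda(u_\eps)\,\nabla\cdot(\phi X)&\le\iint\phi\,|\nabla\Lambda(u_\eps)|\\
&\le\iint W(u_\eps)(\partial_t\phi+V_\eps\cdot\nabla\phi)+g(0)\iint|\eps\nabla u_\eps^m|^{p-1}|\nabla\phi| .
\end{align*}
The last term tends to zero by (\ref{scaledenergy}). With Lemma \ref{flux} we conclude that
\begin{equation}\label{limit}
\iint\lambda\,\nabla\cdot(\phi X)\le\iint w\,(\partial_t\phi+\bar V\cdot\nabla\phi).
\end{equation}

\medskip\noindent
{\bf Step 2. Following the path.} Let $\psi\ge0$ be smooth, radial and nonincreasing, equal to $1$ in $B_\rho$ and supported in $B_{2\rho}$. Let $X(x)=-x/\max(|x|,\rho)$. Then
\[
\nabla\cdot(\psi X)\ge|\nabla\psi|-\frac N\rho\,\psi .
\]
Center both $\psi$ and $X$ at $\xi(t)$, and take $\phi=\chi(t)\psi$ with $0\le\chi\in C^1_c(0,T')$. From (\ref{tube}) and (\ref{limit}),
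\[
\iint\chi\,(\lambda-Jw)\,|\nabla\psi|\le\iint\chi'\,w\,\psi+\frac N\rho\iint\chi\,\lambda\,\psi .
\]
The left side is nonnegative by (\ref{order}). This is the step where the exact constant of the variational principle is used. Thus $I(t)=\int w\,\psi(x-\xi(t))\,dx$ satisfies $I'\le(NC_0/\rho)I$ in the sense of distributions in $(0,T')$.

Now apply Lemma \ref{clear} at time zero, with $b$ arbitrarily close to $1$, to balls of radius $s\le\rho$ centered in $B_{3\rho}(\xi(0))$. In the original variables these balls have radius $s/\eps$. It follows that $u_\eps\to1$ in $B_{3\rho}(\xi(0))\times[\sigma s,2\sigma s]$ for every $s\in(0,\rho]$. Hence $I$ vanishes for small $t$, and by Gronwall's inequality it vanishes in $(0,T')$.

Since $W>0$ in $[0,1)$ and the subsequence was arbitrary, $u_\eps\to1$ in $L^1$ of the tube $\{|x-\xi(t)|<\rho,\ 0<t<T'\}$.

\medskip\noindent
{\bf Step 3. Uniform convergence.} Choose $s>0$ so that $B_s(\xi(T))\times[T-2\sigma s,T]$ lies in the tube. By Fubini's theorem there are times $t_\eps\in[T-\frac74\sigma s,\,T-\frac54\sigma s]$ such that
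$|B_s(\xi(T))\cap\{u_\eps(\cdot,t_\eps)<a\}|\to0$. For each $b\in(\theta,1)$ and all small $\eps$, Lemma \ref{clear} gives $u_\eps\ge b$ in $B_{\sigma s}(\xi(T))\times[T-\frac14\sigma s,\,T+\frac14\sigma s]$. So every point of $\mathcal R$ has a neighborhood in which $u_\eps\to1$ uniformly.
\end{proof}

We return to a single flow in the original variables. We say that $V$ has \emph{mean zero} if
\begin{equation}\label{meanzero}
\inf_{L>0}\ \limsup_{R\to\infty}\ \frac1{R^{N+1}}\int_0^R\!\!\int_{B_R}|\langle V\rangle_L|\,dx\,dt=0 .
\end{equation}
This holds for periodic flows with zero average. It holds for flows with a uniformly bounded stream function, whatever their dependence on time. By the ergodic theorem it also holds for almost every realization of a stationary ergodic flow with zero expectation.

\begin{theorem}[A flow of mean zero never slows a front]\label{spread}
Let $m>0$, $p>1$, and assume (\ref{flow}), (\ref{reaction}) and (\ref{meanzero}). For every $a\in(\theta,1)$ there is $R_0$ such that every solution with $u(\cdot,0)\ge a$ in $B_{R_0}$ satisfies (\ref{spreadIntro}).
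\end{theorem}

\begin{proof}
Fix $0<c<c_*$, $b\in[a,1)$ and $\Theta\ge1/c$. We claim that there is $R_1$ such that, for every solution, every $R\ge R_1$ and every $t_0\in[0,\Theta R]$,
\begin{equation}\label{doubling}
u(\cdot,t_0)\ge a\text{ in }B_R\quad\Longrightarrow\quad u(\cdot,t)\ge b\text{ in }B_{R+c(t-t_0)}\ \text{ for all }t\ge t_0+R/c .
\end{equation}

Consider first the times $R/c\le t-t_0\le3R/c$. Suppose the claim fails in this range for solutions $u_n$, radii $R_n\to\infty$ and times $t_n\le\Theta R_n$. Put $\eps=1/R_n$ and $u_\eps(x,t)=u_n(R_nx,t_n+R_nt)$. By (\ref{meanzero}), the flows $V(R_nx,t_n+R_nt)$ satisfy condition ii) of Theorem \ref{huygens} with $\bar V=0$. For $\mathcal O=B_1$, the set $\mathcal R$ contains the compact set $\{|x|\le1+ct,\ 1/c\le t\le3/c\}$. So $u_\eps\to1$ uniformly there, which is a contradiction.

At time $t_0+R/c\le2\Theta R$ the hypothesis of (\ref{doubling}) holds again, with radius $2R$. Iterating, we obtain (\ref{doubling}) for all later times.

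Now fix one speed $c_1\in(0,c_*)$, and let $R_0$ be the radius $R_1$ for $c=c_1$, $b=a$, $\Theta=1/c_1$. If $u(\cdot,0)\ge a$ in $B_{R_0}$, then $u(\cdot,t_0)\ge a$ in $B_{c_1t_0}$ for all large $t_0$. Given $c\in[c_1,c_*)$ and $b\in[a,1)$, apply (\ref{doubling}) with $R=c_1t_0$, $\Theta=1/c_1$ and $t_0$ large. Since $c$ and $b$ are arbitrary, (\ref{spreadIntro}) follows.
\end{proof}

For ignition reactions $R_0$ must depend on the flow, because a strong flow can quench a flame of given size \cite{CKR}.

\section{Periodic flows: a Damk\"ohler type bound}

From here on $m=1$ and $p=2$, so that $k=2\sqrt{fgh}$. In this section $V=V(x)$ is of class $C^{1,\alpha}$, incompressible, $\Z^N$-periodic and of zero average. The reaction term is Lipschitz, and of class $C^{1,\alpha}$ if $\theta=0$.

A pulsating front with speed $c\ne0$ in the direction of a unit vector $e$ is a classical solution $0<u<1$ of (\ref{pde}) of the form $u=\varphi(x\cdot e-ct,x)$. Here $\varphi(s,x)$ is periodic in $x$, and tends uniformly to $1$ as $s\to-\infty$ and to $0$ as $s\to\infty$. Such fronts are constructed in \cite{Xin,BH}. The mean area of the isotherm $\{u=\tau\}$ per unit cross section is
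\[
\mathcal A(\tau)=|c|\int_{\R}\mathcal H^{N-1}\big(\{x\in[0,1)^N:u(x,t)=\tau\}\big)\,dt .
\]
Damk\"ohler's rule states that $c/c_*$ equals the area of the flame per unit cross section. We obtain it as an inequality, with the area averaged over the isotherms.

\begin{theorem}\label{periodic}
Every pulsating front satisfies $\mathcal A\ge1$ almost everywhere, and
\begin{equation}\label{damkohler}
c\ \ge\ \sup_{g\in\mathcal D}\frac{2\int_0^1\sqrt{fgh}\;\mathcal A\,du}{\int_0^1g\,du}\ \ge\ c_* .
\end{equation}
There is a pulsating front with speed $c_*$ in the direction $e$ if and only if $V\cdot e\equiv0$.
\end{theorem}

\begin{proof}
In the variables $(s,x)$, the operators $\partial_t$ and $\nabla$ become $-c\,\partial_s$ and $e\,\partial_s+\nabla_x$. Double integrals in this proof are taken over $\R\times[0,1)^N$ with respect to $ds\,dx$.

Let $g\ge0$ be bounded, nonincreasing and locally Lipschitz in $(0,1)$, and let $G(u)=\int_0^ug$. Then
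\[
\partial_tG(u)+\nabla\cdot\big(G(u)V-g(u)\nabla u\big)=h|\nabla u|^2+fg .
\]
Multiply by $\chi_n(s)=\min\{1,(n+1-|s|)_+\}$ and integrate. The left side becomes
\[
\iint\chi_n'\,\big(cG-G\,V\cdot e+g\,e\cdot\nabla u\big).
\]
By parabolic estimates $\nabla u\to0$ as $|s|\to\infty$, and $V$ has zero average. Letting $n\to\infty$ we find
\begin{equation}\label{identity}
c\int_0^1g\,du=\iint\big(h|\nabla u|^2+fg\big).
\end{equation}
By truncation and monotone convergence, (\ref{identity}) also holds for unbounded integrable $g$.

For $\beta\ge0$ bounded, the coarea formula and an integration with the same cutoff give
\[
\int_0^1\beta\,\mathcal A=\iint\beta(u)|\nabla u|\ge-\iint\beta(u)\,e\cdot\nabla u=\int_0^1\beta .
\]
Hence $\mathcal A\ge1$. Since $h|\nabla u|^2+fg\ge k|\nabla u|$, (\ref{damkohler}) follows from (\ref{identity}) and Proposition \ref{laminar}.

If $V\cdot e\equiv0$, the planar wave is a front of speed $c_*$. Conversely, suppose that $c=c_*$. Recall that $c_*\ge2\sqrt{f'(0)}$ when $\theta=0$ \cite{AW}. We distinguish two cases.

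\medskip\noindent
{\bf i) Case $\theta>0$, or $\theta=0$ and $c_*>2\sqrt{f'(0)}$.} Let $y$ solve (\ref{phase}) with speed $c_*$, and let $g=\exp(-\int_{1/2}^uf/y^2)$. If $\theta>0$, $g$ is bounded. If $\theta=0$, then $y(u)/u$ tends, as $u\to0$, to the larger root $\lambda_+$ of $\lambda^2-c_*\lambda+f'(0)=0$ \cite{AW}. Thus $uf/y^2\to f'(0)/\lambda_+^2<1$, and $g$ is integrable.

For this $g$ we have $fg=hy^2$ and $k=2hy=c_*g-(gy)'$. The product $gy$ vanishes at $u=1$, and also at $u=0$ because $y\le c_*u$. So $\int_0^1k=c_*\int_0^1g$. By (\ref{identity}), $k(u)|\nabla u|$ is integrable, and as before $-\iint k(u)\,e\cdot\nabla u=\int_0^1k$. Subtracting this from (\ref{identity}),
\[
(c-c_*)\int_0^1g\,du=\iint h(u)\,|\nabla u+y(u)e|^2 .
\]
Hence $\nabla u=-y(u)e$ wherever $u>\theta$, and in particular in a region $x\cdot e-ct<s_0$. There $\int_{1/2}^udv/y(v)=S(t)-x\cdot e$ for some function $S$. Substitution in (\ref{pde}) gives $V\cdot e=S'(t)-c_*$. So $V\cdot e$ is constant in a half space. Being periodic with zero average, it vanishes.

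\medskip\noindent
{\bf ii) Case $\theta=0$ and $c_*=2\sqrt{f'(0)}$.} Here $f'(0)>0$ and the known linear theory suffices. The speed of any pulsating front is at least the minimal speed of the KPP problem with the same flow and the same $f'(0)$ \cite{BH,Ha}. That speed exceeds $2\sqrt{f'(0)}$ unless $V\cdot e\equiv0$ \cite{Be,BHN}.
\end{proof}

\section{Random flows: the asymptotic shape}

Let $\Z^N$ act ergodically, by measure preserving maps, on a probability space. We consider
\begin{equation}\label{random}
\partial_tu+V(x,\omega)\cdot\nabla u=\Delta u+r(x,u,\omega),
\end{equation}
where $V$ and $r$ are jointly measurable and stationary under integer translations. The flow satisfies (\ref{flow}) and $\mathbb E\int_{[0,1]^N}V\,dx=0$. The reaction is $M$-Lipschitz in $u$, vanishes at $u=0$ and $u=1$, and satisfies $r\ge f(u)$ with $f$ as in (\ref{reaction}). The main example is $r=f(u)$. The Cauchy problem is well posed and obeys the comparison principle. Its solutions are measurable in $\omega$ and continuous for $t>0$.

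\begin{theorem}[Asymptotic shape]\label{shape}
There is a deterministic compact convex set $\mathcal S\supset B_{c_*}$ such that the following holds almost surely. Let $u$ be any solution of (\ref{random}) with compactly supported initial datum $0\le u_0\le1$ which tends to $1$ locally uniformly. Then, as $t\to\infty$,

\medskip\noindent
{\rm i)} $u(tx,t)\to1$ locally uniformly for $x$ in the interior of $\mathcal S$;

\medskip\noindent
{\rm ii)} $\displaystyle\int_{\R^N\setminus\mathcal S}\big(u(tx,t)-\theta\big)_+\,dx\to0$;

\medskip\noindent
{\rm iii)} if $\liminf_{u\to0}f(u)/u>0$, then $u(tx,t)\to0$ uniformly outside every neighborhood of $\mathcal S$.
\end{theorem}

By Theorem \ref{spread}, $u$ tends to $1$ whenever $u_0\ge a>\theta$ in a sufficiently large ball. For every monostable reaction, i) and ii) say that $u(t\,\cdot,t)$ converges in $L^1(\R^N)$ to the characteristic function of $\mathcal S$.

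\begin{proof}
By the ergodic theorem (\ref{meanzero}) holds almost surely. Let $C_1=1+2M$. Comparison with exponential plane waves shows that a solution initially supported in $B_\rho(x_0)$ satisfies
\begin{equation}\label{exp}
u(x,t)\le\exp\big(\rho+C_1t-|x-x_0|\big).
\end{equation}

\medskip\noindent
{\bf Construction of $\mathcal S$.} Fix $a\in(\theta,1)$ and $c\in(0,c_*)$. For $j\in\Z^N$ let $u^j$ be the solution with initial datum $a\,\mathbf 1_{B_R(j)}$. Call $j$ \emph{good} if $u^j\ge a$ in $B_{R+ct}(j)$ for all $t\ge R/c$. By (\ref{doubling}) we can fix $R$ so that the origin is good with positive probability. By the ergodic theorem, almost surely, the distance from $x$ to the good points is $o(|x|)$ as $|x|\to\infty$.

For good $j$ and $x\in\R^N$ define
\[
T(j,x)=\inf\{\tau\ge0:\ u^j\ge a\text{ in }B_R(x)\times(\tau,\infty)\},
\]
and let $d_0(x,x')=(R+|x-x'|)/c$. Then $T(j,x)\le d_0(j,x)$. By comparison, $T(i,x)\le T(i,j)+T(j,x)$ for good $i,j$. We extend $T$ to all points by setting
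\[
d(x,x')=\min\Big\{d_0(x,x'),\ \inf_{i,j\ {\rm good}}\big[d_0(x,i)+T(i,j)+d_0(j,x')\big]\Big\}.
\]
The function $d$ is stationary and $(1/c)$-Lipschitz in each variable, and $0\le d\le d_0$. It satisfies the triangle inequality, because $d_0$ and $T$ do and $d_0(j,x)+d_0(x,i)\ge T(j,i)$ for good $i,j$. For the same reasons,
\begin{equation}\label{dT}
T(i,x)\le d(i,x),\qquad d(i,j)\le T(i,j)+2R/c\qquad(i,j\text{ good},\ x\in\R^N).
\end{equation}

By Kingman's subadditive theorem \cite{Ki}, $d(0,nj)/n$ converges almost surely and in $L^1$ to a limit $\mu(j)$, for each $j\in\Z^N$. The Lipschitz bound makes this limit invariant under all integer translations, hence deterministic. Taking expectations shows that $\mu$ is subadditive. So $\mu$ extends to a convex, positively homogeneous, Lipschitz function on $\R^N$. Using the Lipschitz bound once more, almost surely
\begin{equation}\label{mu}
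d(0,x)=\mu(x)+o(|x|)\qquad\text{as }|x|\to\infty .
\end{equation}
By (\ref{exp}) and (\ref{dT}), $|x|/C_1\le\mu(x)\le|x|/c$. We set $\mathcal S=\{\mu\le1\}$.

\medskip\noindent
{\bf Reduction to one solution.} Fix $\omega$ for which all of the above holds. Fix a good point $j_0$ and let $v=u^{j_0}$. Since $v(\cdot,\tau)\ge v(\cdot,0)$ for $\tau\ge R/c$,
\begin{equation}\label{mono}
v(\cdot,t+\tau)\ge v(\cdot,t)\qquad\text{for }t\ge0,\ \tau\ge R/c .
\end{equation}
By Lemma \ref{clear}, $v\to1$ locally uniformly.

Let $u$ be as in the statement. Clearly $u(\cdot,t_1)\ge v(\cdot,0)$ for some $t_1$. For the opposite comparison we use Aronson's bounds \cite{Ar}: for $0<t\le1$, the fundamental solution of $\partial_t+V\cdot\nabla-\Delta$ lies between $C^{-1}t^{-N/2}e^{-C|x-x'|^2/t}$ and $Ct^{-N/2}e^{-|x-x'|^2/(Ct)}$. Together with (\ref{mono}) they give $v(x,t)\ge\delta e^{-2C|x|^2}$ for all $t\ge1+R/c$, with $\delta>0$. For a small fixed $s>0$ they give $u(x,s)\le C'e^{-3C|x|^2}$. Also $\sup u(\cdot,s)<1$, by the strong maximum principle. Since $v\to1$ locally uniformly, $u(\cdot,s)\le v(\cdot,t_2)$ for some $t_2$.

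Thus $u$ lies between two time translates of $v$, and it suffices to prove i)--iii) for $v$.

\medskip\noindent
{\bf i)} Let $K\subset\{\mu<1\}$ be compact, let $b\in(\theta,1)$, and take $R_*$ from Lemma \ref{clear}. By (\ref{dT}) and (\ref{mu}), for large $t$ and all $x\in tK$ we have $v\ge a$ in $B_{R_*}(x)$ at time $t-\sigma R_*$. Lemma \ref{clear} gives $v(x,t)\ge b$.

\medskip\noindent
{\bf ii)} In view of (\ref{exp}), it is enough to consider the integral over a compact set $K$ on which $\mu>1+2\beta$, with $0<\beta<1$. Suppose that $\int_K(v(t_nx,t_n)-\theta)_+\,dx\ge\delta>0$ for a sequence $t_n\to\infty$.

Let $B$ be an open ball containing $K$. By (\ref{energy}) there are times $s_n\in[t_n+R/c,\,(1+\beta)t_n]$ with
\[
\int_{t_nB}\big(|\nabla v|^2+f(v)\big)(x,s_n)\,dx\le C\,t_n^{N-1}.
\]
Put $v_n(x)=v(t_nx,s_n)$, and let $\Lambda$ correspond to $g=2-u$. Since $|\nabla\Lambda(v)|\le|\nabla v|^2+2f(v)$, the functions $\Lambda(v_n)$ are bounded in $BV(B)$. Moreover $f(v_n)\to0$ in $L^1(B)$. Now $\Lambda$ is constant in $[0,\theta]$ and strictly decreasing in $[\theta,1]$. So, along a subsequence, $\max(v_n,\theta)$ converges almost everywhere in $B$ to a function with values in $\{\theta,1\}$. Let $E$ be the set where the limit is $1$. By (\ref{mono}), $|E\cap K|\ge\delta$.

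Let $x_*\in K$ be a point of density of $E$, and take $\eta$ from Lemma \ref{clear} with $b=a$. Choose $\rho<\beta$ with $B_\rho(x_*)\subset B$ and $|B_\rho(x_*)\setminus E|<\eta\rho^N$. For large $n$, Lemma \ref{clear} gives $v\ge a$ in $B_{\sigma\rho t_n}(t_nx_*)$ at time $s_n+\sigma\rho t_n$. There are good points $j_n$ with $j_n/t_n\to x_*$. For large $n$ the ball $B_R(j_n)$ lies in $B_{\sigma\rho t_n}(t_nx_*)$, so (\ref{mono}) gives
\[
T(j_0,j_n)\le s_n+\sigma\rho t_n+R/c .
\]
Now (\ref{dT}) and (\ref{mu}) give $\mu(x_*)\le1+\beta+\sigma\rho<1+2\beta$, a contradiction. This proves ii). The inclusion $\mathcal S\supset B_{c_*}$ follows from ii) and Theorem \ref{spread}.

\medskip\noindent
{\bf iii)} Here $\theta=0$. Suppose the statement fails. By (\ref{exp}) there are $\delta>0$, $t_n\to\infty$ and $x_n$ with $v(x_n,t_n)\ge2\delta$ and $x_n/t_n\to x_*\notin\mathcal S$. By interior H\"older estimates, $v(\cdot,t_n)\ge\delta$ in $B_\rho(x_n)$ for a fixed $\rho>0$. Let $w$ be the solution with initial datum $\delta\,\mathbf 1_{B_\rho(x_n)}$, and put
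\[
I(t)=\int\big(2w-\tfrac12w^2\big)\,dx,\qquad D(t)=\int\big(|\nabla w|^2+f(w)\big)\,dx .
\]
Apply Lemma \ref{local} with $g=2-u$ and smooth cutoffs $\phi(x)\uparrow1$. The constant $W(0)$ drops out by incompressibility, and the terms containing derivatives of $\phi$ tend to zero by (\ref{exp}). We get $I(t)\ge I(0)+\int_0^tD$.

Where $w\le1/2$ we have $w\le Cf(w)$, so $I\le CD+2|\{w>1/2\}|$. The gradient of $\min\{(w-\frac14)_+,\frac14\}$ has $L^1$ norm at most $CD$. By Sobolev's inequality, $|\{w>1/2\}|^{1-1/N}\le CD$ whenever this set is not empty. Hence $CD\ge\min(I,I^{1-1/N})$. Since $I\ge I(0)>0$, it follows that $I(t)\ge\kappa t^N$, with $\kappa>0$ independent of $n$.

By (\ref{exp}), the integral of $w$ outside $B_{2C_1t}(x_n)$ tends to zero as $t\to\infty$. So for fixed $\beta>0$ and large $n$, comparison gives
\[
\int_{B_{2C_1\beta t_n}(x_n)}v\big(x,(1+\beta)t_n\big)\,dx\ge\frac\kappa4\,(\beta t_n)^N .
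\]
For small $\beta$ and large $n$ this ball lies outside $(1+\beta)t_n\mathcal S$. This contradicts ii).
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{clear}]
We may take $x_0=0$ and $t_0=0$. Constants below depend only on $a,b,N,m,p,M,f$. Put $a'=(a+\theta)/2$, $b'=(1+b)/2$ and $\rho=2\sigma R$. Assume $\rho\ge1$, and let $Q=B_\rho\times(0,\rho)$.

First we use (\ref{cacc}) with $\ell=a^m$ and $\zeta=(1-(|x|+Mt)/R)_+$. Since $(\partial_t+V\cdot\nabla)\zeta^p\le0$,
\[
\int\zeta^p\,W_\ell(u(t))\,dx\le\eta R^N+CR^{N+1-p},\qquad 0\le t\le\rho .
\]
In $Q$ we have $\zeta\ge3/4$, and $W_\ell(a')>0$. This bounds the measure of $Q\cap\{u<a'\}$. By (\ref{energy}), the set $Q\cap\{a'\le u<b'\}$ has measure at most $CR^N$. Hence
\begin{equation}\label{start}
|Q\cap\{u<b'\}|\le C\,\big(\eta+R^{1-p}+R^{-1}\big)\,\rho^{N+1}.
\end{equation}

Next we run De Giorgi's iteration, with time scaled like space. For $n\ge0$ let
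\[
\rho_n=\frac\rho2(1+2^{-n}),\qquad Q_n=B_{\rho_n}\times(\rho-\rho_n,\rho),\qquad \ell_n=b^m+2^{-n}\big((b')^m-b^m\big),
\]
and let $E_n=|Q_n\cap\{z<\ell_n\}|$. Let $\zeta$ equal $1$ in $Q_{n+1}$ and vanish on the bottom and the side of $Q_n$, with $|\nabla\zeta|+|\partial_t\zeta|\le C2^n/\rho$. Since $\rho\ge1$, (\ref{cacc}) gives
\begin{equation}\label{dg}
\sup_t\int\zeta^pW_{\ell_n}(u)+\iint_{\{z<\ell_n\}}\zeta^p\big(|\nabla z|^p+f(u)(\ell_n-z)\big)\le\frac{C^{n+1}E_n}\rho .
\end{equation}
Put $\ell'=(\ell_n+\ell_{n+1})/2$ and
\[
q=\zeta^p\min\Big\{1,\ \frac{(\ell'-z)_+}{\ell'-\ell_{n+1}}\Big\}.
\]
Where $z<\ell'$ we have $W_{\ell_n}(u)\ge4^{-n}/C$. Where $\ell_{n+1}<z<\ell'$ we have $b<u<b'$, so $f(u)(\ell_n-z)\ge2^{-n}/C$ and
\[
|\nabla z|\le|\nabla z|^p+1\le C2^n\big(|\nabla z|^p+f(u)(\ell_n-z)\big).
\]
Thus (\ref{dg}) implies $\sup_t\int q+\iint|\nabla q|\le C^{n+1}E_n/\rho$.

Now $q=1$ in $Q_{n+1}\cap\{z<\ell_{n+1}\}$. By the inequalities of H\"older and Sobolev,
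\[
E_{n+1}\le\iint q^{1+1/N}\le C\Big(\sup_t\int q\Big)^{1/N}\iint|\nabla q|\le\Big(\frac{C^{n+1}E_n}\rho\Big)^{1+1/N}.
\]
For $Y_n=E_n/\rho^{N+1}$ the powers of $\rho$ cancel, and $Y_{n+1}\le C^{n+1}Y_n^{1+1/N}$. Hence $Y_n\to0$ if $Y_0$ lies below a threshold independent of $\rho$. By (\ref{start}) this is so when $\eta$ is small and $R$ is large. Then $u\ge b$ almost everywhere in $B_{\rho/2}\times(\rho/2,\rho)$. By continuity in $L^1_{\rm loc}$, the bound holds at every time of the closed interval.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flux}]
Let $\psi$ be a test function, and let $K\subset\R^N\times(0,\infty)$ be a compact neighborhood of its support. Put $H_\eps=\psi\,W(u_\eps)$. Moving the average from one factor to the other, we have for small $l$
\begin{equation}\label{split}
\Big|\iint H_\eps\,(V_\eps-\bar V)\Big|\le C\sup_{Y\in[0,1]^{N+1}}\|H_\eps(\cdot-lY)-H_\eps\|_{L^1}+C\,\|\langle V_\eps-\bar V\rangle_l\|_{L^1(K)} .
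\end{equation}
For $0<\delta\le1$ let
\[
\alpha_\eps(\delta)=\sup_{|x'|\le\delta}\|u_\eps(\cdot+x',\cdot)-u_\eps\|_{L^1(K)},
\]
and let $u_\eps^\delta$ be the mollification of $u_\eps$ in $x$ at scale $\delta$. Then $\|u_\eps^\delta-u_\eps\|_{L^1(K)}\le\alpha_\eps(\delta)$.

By (\ref{scaledenergy}), the fluxes and the source $r_\eps/\eps$ in (\ref{scaled}) are bounded in $L^1_{\rm loc}$. Hence $\partial_tu_\eps^\delta$ and $\nabla u_\eps^\delta$ have norms at most $C/\delta$ in $L^1(K)$. So a translation by $lY$ changes $u_\eps$ by at most $2\alpha_\eps(\delta)+Cl/\delta$ in $L^1(\operatorname{supp}\psi)$. Since $W$ and $\psi$ are bounded and uniformly continuous, the first term on the right of (\ref{split}) is small whenever $\alpha_\eps(\delta)$ and $l/\delta$ are small.

\medskip\noindent
{\bf Case i).} Take $g=2-u^m$. Since $\theta=0$, the corresponding $\Lambda$ has a continuous inverse. By (\ref{perimeter}) and (\ref{scaledenergy}), $\nabla\Lambda(u_\eps)$ is bounded in $L^1_{\rm loc}$. Hence $\alpha_\eps(\delta)\to0$ as $\delta\to0$, uniformly in $\eps$. For fixed $l$, weak convergence implies that $\langle V_\eps-\bar V\rangle_l\to0$ pointwise and boundedly. Take $l=\delta^2$ in (\ref{split}), and let first $\eps\to0$ and then $\delta\to0$.

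\medskip\noindent
{\bf Case ii).} By (\ref{scaledenergy}), $\eps\nabla u_\eps^m\to0$ in $L^p_{\rm loc}$. Since $z\mapsto z^{1/m}$ is uniformly continuous in $[0,1]$, $\alpha_\eps(\eps L')\to0$ for every fixed $L'$. Take $l=\eps L$ and $\delta=\eps L'$ in (\ref{split}). Let $\eps\to0$, then let $L'\to\infty$, and finally take the infimum over $L$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} H.~W. Alt, S. Luckhaus, Quasilinear elliptic-parabolic differential equations, Math. Z. 183 (1983), 311--341.

\bibitem{Ar} D.~G. Aronson, Non-negative solutions of linear parabolic equations, Ann. Scuola Norm. Sup. Pisa 22 (1968), 607--694.

\bibitem{AW} D.~G. Aronson, H.~F. Weinberger, Multidimensional nonlinear diffusion arising in population genetics, Adv. Math. 30 (1978), 33--76.

\bibitem{AV} A. Audrito, J.~L. V\'azquez, The Fisher-KPP problem with doubly nonlinear diffusion, arXiv:1601.05718.

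\bibitem{BD1} R.~D. Benguria, M.~C. Depassier, Variational characterization of the speed of propagation of fronts for the nonlinear diffusion equation, Comm. Math. Phys. 175 (1996), 221--227.

\bibitem{BD2} R.~D. Benguria, M.~C. Depassier, Speed of fronts of the reaction-diffusion equation, Phys. Rev. Lett. 77 (1996), 1171--1173.

\bibitem{BD3} R.~D. Benguria, M.~C. Depassier, Variational characterization of the speed of reaction diffusion fronts for gradient dependent diffusion, arXiv:1706.08197.

\bibitem{Be} H. Berestycki, The influence of advection on the propagation of fronts in reaction-diffusion equations, in: Nonlinear PDEs in Condensed Matter and Reactive Flows, NATO Science Series C 569, Kluwer, 2002.

\bibitem{BH} H. Berestycki, F. Hamel, Front propagation in periodic excitable media, Comm. Pure Appl. Math. 55 (2002), 949--1032.

\bibitem{BHN} H. Berestycki, F. Hamel, N. Nadirashvili, The speed of propagation for KPP type problems. I: Periodic framework, J. Eur. Math. Soc. 7 (2005), 173--213.

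\bibitem{BIN} D. Burago, S. Ivanov, A. Novikov, Feeble fish in time-dependent waters and homogenization of the G-equation, Comm. Pure Appl. Math. 73 (2020), 1453--1489.

\bibitem{CNS} P. Cardaliaguet, J. Nolen, P.~E. Souganidis, Homogenization and enhancement for the G-equation, Arch. Ration. Mech. Anal. 199 (2011), 527--561.

\bibitem{CS} P. Cardaliaguet, P.~E. Souganidis, Homogenization and enhancement of the G-equation in random environments, Comm. Pure Appl. Math. 66 (2013), 1582--1628.

\bibitem{CKOR} P. Constantin, A. Kiselev, A. Oberman, L. Ryzhik, Bulk burning rate in passive-reactive diffusion, Arch. Ration. Mech. Anal. 154 (2000), 53--91.

\bibitem{CKR} P. Constantin, A. Kiselev, L. Ryzhik, Quenching of flames by fluid advection, Comm. Pure Appl. Math. 54 (2001), 1320--1342.

\bibitem{Da} G. Damk\"ohler, Der Einfluss der Turbulenz auf die Flammengeschwindigkeit in Gasgemischen, Z. Elektrochem. 46 (1940), 601--626.

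\bibitem{DGQ} Y. Du, A. G\'arriz, F. Quir\'os, Travelling-wave behaviour in doubly nonlinear reaction-diffusion equations, arXiv:2009.12959.

\bibitem{Ha} F. Hamel, Qualitative properties of monostable pulsating fronts: exponential decay and monotonicity, J. Math. Pures Appl. 89 (2008), 355--399.

\bibitem{HPS} S. Heinze, G. Papanicolaou, A. Stevens, Variational principles for propagation speeds in inhomogeneous media, SIAM J. Appl. Math. 62 (2001), 129--148.

\bibitem{Ki} J.~F.~C. Kingman, The ergodic theory of subadditive stochastic processes, J. Roy. Statist. Soc. B 30 (1968), 499--510.

\bibitem{KR} A. Kiselev, L. Ryzhik, Enhancement of the traveling front speeds in reaction-diffusion equations with advection, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001), 309--358.

\bibitem{KPP} A.~N. Kolmogorov, I.~G. Petrovskii, N.~S. Piskunov, \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique, Bull. Univ. Moscou A 1 (1937), 1--25.

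\bibitem{LZ} J. Lin, A. Zlato\v s, Stochastic homogenization for reaction-diffusion equations, Arch. Ration. Mech. Anal. 232 (2019), 813--871.

\bibitem{LS} P.-L. Lions, P.~E. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, Comm. Partial Differential Equations 30 (2005), 335--375.

\bibitem{MS} A.~J. Majda, P.~E. Souganidis, Large scale front dynamics for turbulent reaction-diffusion equations with separated velocity scales, Nonlinearity 7 (1994), 1--30.

\bibitem{NX} J. Nolen, J. Xin, Asymptotic spreading of KPP reactive fronts in incompressible space-time random flows, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 815--839.

\bibitem{Xin} J. Xin, Existence of planar flame fronts in convective-diffusive periodic media, Arch. Ration. Mech. Anal. 121 (1992), 205--233.

\bibitem{Zl} A. Zlato\v s, Reaction-diffusion front speed enhancement by flows, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 711--726.

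\end{thebibliography}

\end{document}
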